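\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\fhi}{\varphi}
\newcommand{\eps}{\varepsilon}

\title[Arithmetic rigidity for piecewise-projective groups]{Arithmetic rigidity for piecewise-projective\\ groups of the line}
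\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Monod's group $H(A)$ over a ring $A$ of real algebraic numbers has the Haagerup property if and only if $A=\ZZ$, and that the Lodha--Moore group does not have it. The reason is a superrigidity phenomenon: locally, positive definite functions close to~$1$ cannot detect any place of $A$ except the given real one. The proof combines the spectral gap of arithmetic lattices with an error-correction principle for almost invariant vectors.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article shows that the groups $H(A)$ of piecewise-projective homeomorphisms of the line acquire a form of Kazhdan's rigidity as soon as the coefficient ring $A<\RR$ contains an algebraic number outside $\ZZ$.

Monod proved in \cite{Mon13} that $H(A)$ is non-amenable for $A\neq\ZZ$, although it has no non-abelian free subgroup. In \cite{Mon23} he compared these groups with one another and with Thompson's group $F$. For a set $S$ of primes, let $\Gamma_S$ be the group of piecewise-$\SL_2(\ZZ[1/S])$ homeomorphisms of the line. He showed that $\Gamma_S$ is never co-amenable in $\Gamma_{S'}$ when $S\subsetneqq S'$. Such gaps concern the position of one group inside another. Since then, OpenAI has proved that $F$ is itself non-amenable \cite{OAI,KL}, and Fujiwara that it is not even weakly amenable \cite{Fuj}. As $F$ lies in every $\Gamma_S$, neither property can tell these groups apart. Is there an intrinsic analytic property that separates integral from non-integral coefficients?

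The natural candidate is the \textbf{Haagerup property}, or a-T-menability: the constant function~$1$ is a pointwise limit of positive definite functions vanishing at infinity. For a countable group, this amounts to having a proper isometric action on a Hilbert space \cite{CCJJV}. Both $F$ \cite{Far} and $\SL_2(A)$ \cite{GHW} have this property. Nevertheless, cutting and pasting destroys it.

\begin{ithm}\label{thm:rings}
If a ring $A<\RR$ contains an algebraic number outside $\ZZ$, then $H(A)$ does not have the Haagerup property. By contrast, $\Gamma_\varnothing$ and its subgroup $H(\ZZ)$ do have it.

In particular, $\Gamma_S$ has the Haagerup property if and only if $S$ is empty.
\end{ithm}

The obstruction is already present in the finitely presented group of Lodha and Moore \cite{LM}, which is obtained from $F$ by adding a single generator.

\begin{ithm}\label{thm:LM}
The Lodha--Moore group does not have the Haagerup property.
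\end{ithm}

Thus this group has no proper action on any CAT(0) cube complex, even of infinite dimension, and it does not embed into Thompson's group $V$. We know of no earlier published result deciding the Haagerup property for it or for the groups $\Gamma_{\{p\}}$.

The Haagerup property passes from a co-amenable subgroup to the whole group \cite[6.1.5]{CCJJV}. For these rings, the gap between $\Gamma_\varnothing$ and $H(A)$ found in \cite{Mon23} is therefore an instance of a much more general one:

\begin{icor}
Let $A$ be a countable ring as in Theorem~\ref{thm:rings}. No subgroup with the Haagerup property is co-amenable in $H(A)$.
\end{icor}

There is no Kazhdan subgroup to blame. Piecewise-projective groups have no infinite Kazhdan subgroups, either on the line \cite{Mon13} or on the circle \cite{Cor18,LMT}. Instead, the rigidity resides in sets of conjugates. In the following statement, which is our main result, $H_\QQ(A)$ is the group with rational breakpoints.

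\begin{ithm}\label{thm:main}
Let $A\neq\ZZ$ be a finitely generated ring of real algebraic numbers. Let $G$ be $H(A)$ or, if $A<\QQ$, the group $H_\QQ(A)$. Let $J\se\RR$ be a compact interval and $\Omega\se\SL_2(\RR)$ a compact set of transformations without pole in $J$.

If normalised positive definite functions $\fhi_n$ on $G$ converge pointwise to $1$, then
\[
\fhi_n(\lambda g\lambda\inv)-\fhi_n(g)\longrightarrow 0
\]
uniformly over all $\lambda\in\Omega\cap\SL_2(A)$ and all $g\in G$ supported in $J$.
\end{ithm}

The matrices $\lambda$ are bounded only at the given real place and can be arbitrarily large at the others. For a fixed $g$, the theorem implies that the set of these conjugates has \textbf{relative property~(T)} in Cornulier's sense \cite{Cor06}: it has bounded orbits in every isometric action of $G$ on a Hilbert space. Thus the proper actions of $\SL_2(A)$, such as the one built from the hyperbolic plane and the Bruhat--Tits tree for $A=\ZZ[1/p]$, have no counterpart for $G$.

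\medskip
The proof is an induction on the size of $\lambda$ at the other places. Each step creates a small error, and these errors must not accumulate. We remove them by running many copies of one test on disjoint intervals and taking a vote, in the spirit of von Neumann's reliable circuits \cite{vN}. Theorem~\ref{thm:correct} makes this possible for almost invariant vectors in arbitrary unitary representations. Its proof adapts the central idea of OpenAI's proof \cite{OAI}, namely the recursive colouring of intervals by a Lipschitz map without approximate fixed points; see Proposition~\ref{prop:colour}. Arithmetic enters because a matrix acts differently on different small intervals. The spectral gap for congruence lattices ensures that these local actions form a representative sample.

For rigidity among other relatives of Thompson's groups, see the recent proof by Fournier-Facio, Sauer and Schesler that higher Brin--Thompson groups are Kazhdan \cite{FSS}. We do not use it.

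\section{Notation and preliminaries}
We follow the notation of \cite{Mon23}. The group $H(A)$ consists of the homeomorphisms of $\RR$ with finitely many pieces in $\SL_2(A)$ whose breakpoints are fixed points of hyperbolic elements of $\SL_2(A)$. For $S\neq\varnothing$ one has $\Gamma_S=H(\ZZ[1/S])$. With rational breakpoints and $A=\ZZ$, one obtains Thurston's model $H_\QQ(\ZZ)$ of Thompson's group, see \cite[\S7]{CFP}.

Until the end of Section~\ref{sec:arith}, we fix $A$ and $G$ as in Theorem~\ref{thm:main} and write $\Lambda=\SL_2(A)$. Let $k$ be the fraction field of $A$ and $\Sigma$ the finite set of places where $A$ is unbounded. The integral closure of $A$ is the ring of $\Sigma$-integers, and $A$ contains a non-zero ideal of it, the conductor. Since $A\neq\ZZ$ and $k$ is real, we have $|\Sigma|\geq2$. By Dirichlet's theorem, $A$ has a unit of infinite order. Hence $\infty$, and with it every rational point, is fixed by a hyperbolic element of $\Lambda$. Rational breakpoints are therefore allowed for both choices of $G$.

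Let $\widehat G$ be the countable group of piecewise-$\Lambda$ homeomorphisms of $\PP^1_\RR$ with the same convention on breakpoints as $G$. Put $U=[0,1]$ and let $L<G$ be the subgroup of elements supported in $U$.

A \textbf{Farey interval} is an arc $\gamma U$ with $\gamma\in\SL_2(\ZZ)$. Any arc with endpoints in $\PP^1_\QQ$ can be cut into finitely many Farey intervals, and their number can be increased by cutting at a mediant. Hence any two such arcs are related by a piecewise-$\SL_2(\ZZ)$ map. We need the following variant of the cut-and-paste of \cite{Mon13,Mon23}.

\begin{lem}\label{lem:paste}
Let $J_1<\dots<J_r$ be disjoint compact intervals in $(0,1)$ and let $\lambda_1,\dots,\lambda_r\in\Lambda$. Suppose that $\lambda_1J_1<\dots<\lambda_rJ_r$ are also disjoint intervals in $(0,1)$. Then some element of $L$ agrees with $\lambda_i$ on a neighbourhood of $J_i$ for every $i$.
\end{lem}

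\begin{proof}
It suffices to extend each $\lambda_i|_{J_i}$ to a slightly larger interval, so that both this interval and its image have rational endpoints. The gaps are then filled with integral pieces. If $A<\QQ$, we simply keep $\lambda_i$. Otherwise, just beyond an end of $J_i$, choose a small Farey interval $I$ such that $\lambda_iI$ lies in the interior of a small Farey interval $\gamma I$ disjoint from $\lambda_iJ_i$, where $\gamma\in\SL_2(\ZZ)$. Then $\gamma\inv\lambda_i$ maps $I$ into its interior, so it is hyperbolic and has a fixed point in $I$. At that point we switch from $\lambda_i$ to $\gamma$.
\end{proof}

For an arc $J$, let $\cA_J$ be the subalgebra of the full group C*-algebra $C^*(\widehat G)$ generated by the elements supported in $J$. Disjoint arcs give commuting algebras, and $\cA=\cA_U$ is the full C*-algebra of $L$. A \textbf{cell} is an element $\tau\in\SL_2(\ZZ)$ with $\tau U\se(0,1)$. It defines an endomorphism $\tau(x)=\tau x\tau\inv$ of $\cA$. Cells are \emph{disjoint} if their intervals are so, and \emph{increasing} if moreover these are listed from left to right. We fix increasing cells $\kappa_0,\kappa_1,\kappa_2,\kappa_3$.

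\medskip
Throughout, $\fhi$ is a state on $\cA$, and $\|x\|_\fhi=\fhi(x^*x)^{1/2}$. A \textbf{defect operator} is a finite sum, with repetitions allowed, of terms $(g-1)^*(g-1)$ with $g\in L$. A quantity depending on $\fhi$ and on further variables is said to be $o(1)$ if the following holds. For each $\eps>0$ there is a defect operator $\Delta$, \emph{independent of these variables}, such that the quantity has modulus at most $\eps$ whenever $\fhi(\Delta)\leq1$. Cells and auxiliary constants are regarded as fixed, and the variables will be indicated each time.

An $o(1)$ quantity tends uniformly to zero along any sequence of states converging to~$1$ pointwise on $L$. The basic example is $\fhi(gxg\inv)-\fhi(x)$ for fixed $g\in L$ and variable $x$ with $\|x\|\leq1$. Thus Lemma~\ref{lem:paste} gives
\begin{equation}\label{eq:move}
\fhi(\tau(x))=\fhi(x)+o(1)\qquad(x\in\cA_J,\ \|x\|\leq1)
\end{equation}
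for any cell $\tau$ and any compact interval $J\se(0,1)$.

Estimates for almost invariant states can be turned into operator inequalities. Unlike the estimates, these can be moved into a cell and multiplied by positive operators from other cells.

\begin{lem}\label{lem:op}
Let $\eps>0$. Suppose that $\fhi(x)\leq\eps+o(1)$ as $x$ ranges over a set of self-adjoint elements $x\leq1$ of $\cA$. Then there is one defect operator $\Delta$ such that $x\leq2\eps+\Delta$ for all of them.
\end{lem}

\begin{proof}
Choose $\Delta$ so that $\fhi(x)\leq2\eps$ whenever $\fhi(\Delta)\leq1$. For every other state, $\fhi(x)\leq1<\fhi(\Delta)$.
\end{proof}

\section{Almost invariant states and error correction}

\subsection{Measuring in disjoint cells}
A \textbf{measurement} is a finite family $(E_n)$ of positive elements of $\cA$ with sum~$1$. Given a state $\fhi$ and disjoint cells $\tau_1,\dots,\tau_r$, the formula
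\[
\Pro(Z_1=n_1,\dots,Z_r=n_r)=\fhi\big(\tau_1(E_{n_1})\cdots\tau_r(E_{n_r})\big)
\]
defines random variables. We say that $Z_i$ is \emph{read in} $\tau_i$. The formula is compatible with omitting cells. Any function of $(Z_1,\dots,Z_r)$ is the outcome of a new measurement, whose elements are sums of the above products.

Every event has probability $\fhi(x)$ for some $0\leq x\leq1$. By Lemma~\ref{lem:paste}, passing to another increasing tuple of cells conjugates $x$ by an element of $L$ that depends only on the cells. Therefore:
\begin{equation}\label{eq:spread}
\parbox{0.82\linewidth}{\itshape any two increasing $r$-tuples of cells give the same joint law, up to $o(1)$ in total variation, uniformly over all measurements.}
\end{equation}
Suppose that the outcomes lie in the unit ball of a real Hilbert space. Let $m,m'$ be their averages over two families of $D$ cells, all $2D$ cells being disjoint. By \eqref{eq:spread}, the numbers $\EE\langle Z_i,Z_j\rangle$ take one value for $i=j$ and one value for $i\neq j$, up to $o(1)$. Expanding the square yields the usual de Finetti estimate
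\begin{equation}\label{eq:deF}
\EE\|m-m'\|^2\leq 4/D+o(1).
\end{equation}

\subsection{The colouring argument}
Consider integer outcomes read from left to right. The next proposition says that if they are often finite, then a middle one must often be a minimum. The recursion in its proof comes from \cite{OAI}. The change is that it terminates because outcomes decrease on one of the two sides, rather than because a tree is finite.

\begin{prop}\label{prop:colour}
There is an absolute constant $C_0$ with the following property. Read a measurement with values in $\{1,\dots,N,\infty\}$ in three fixed increasing cells, and put
\[
q=\Pro\big(Z_2<\infty,\ Z_2\leq Z_1,\ Z_2\leq Z_3\big).
\]
Then $\Pro(Z_2<\infty)\leq C_0\sqrt q+o(1)$, uniformly in $N$ and in the measurement.
\end{prop}

\begin{proof}
By Benyamini--Sternfeld \cite{BS}, the closed unit ball of $\ell^2$ has a self-map $f$ which is Lipschitz, say with constant $\ell$, and satisfies $\|f(x)-x\|\geq c$ for some $c>0$ and all $x$.

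Fix $D$ and increasing cells $\sigma_{-D},\dots,\sigma_0,\dots,\sigma_D$. For a word $w=j_1\cdots j_n$ in the non-zero indices, put $\sigma_w=\sigma_{j_1}\cdots\sigma_{j_n}$. The cells $\sigma_w\sigma_0$ are pairwise disjoint, and we read $Z_w$ in $\sigma_w\sigma_0$. The children $wj$ of $w$ form a side $+$ and a side $-$, according to the sign of $j$. Let $u_w^\pm$ be the proportion of children on the side $\pm$ with $Z_{wj}\geq Z_w$. Put $u_w=\min(u_w^+,u_w^-)$ if $Z_w<\infty$, and $u_w=0$ otherwise. The cell $\sigma_w\sigma_0$ lies between the two sides, so \eqref{eq:spread} gives
\[
\EE u_w^2\leq\EE\big(1_{Z_w<\infty}\,u_w^+u_w^-\big)\leq q+o(1)\qquad(|w|\leq1).
\]

We define colours $p_w$ in the unit ball. If $Z_w=\infty$, let $p_w=0$. Otherwise choose the side on which $u_w^\pm$ is smaller, taking $+$ in case of a tie, and let
\[
p_w=f\Big(\frac1D\sum_j 1_{Z_{wj}<Z_w}\,p_{wj}\Big),
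\]
where the sum is over that side. This is a definition by induction on $Z_w$. It expresses $p_w$ as one and the same function of finitely many outcomes at and below $w$. Hence the colours are the outcomes of a single measurement read in the cells $\sigma_w$, and \eqref{eq:deF} applies to them.

Let $m_w^\pm$ be the average of the colours on the side $\pm$ of $w$, and put $m=m_\varnothing^-$. For $j>0$ we have
\[
\big\|p_j-1_{Z_j<\infty}f(m)\big\|\leq\ell\big(u_j+\|m_j^+-m\|+\|m_j^--m\|\big).
\]
Let $v^\pm$ be the proportion of finite outcomes on the side $\pm$ of the empty word. Average over $j>0$ and apply \eqref{eq:deF} to the pairs $(m_j^\pm,m)$ and $(m_\varnothing^+,m)$. This gives
\[
\EE\|m-v^+f(m)\|\leq\ell\sqrt q+(4\ell+2)/\sqrt D+o(1).
\]
On the other hand, $c\leq\|m-v^+f(m)\|+1-v^+$. When $Z_\varnothing<\infty$ we have $1-v^\pm\leq u_\varnothing^\pm$, and hence $1-v^+\leq u_\varnothing+|v^+-v^-|$. Applying \eqref{eq:deF} to $v^\pm$ as well, we conclude that
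\[
c\,\Pro(Z_\varnothing<\infty)\leq(\ell+1)\sqrt q+(4\ell+4)/\sqrt D+o(1).
\]
Since $D$ is arbitrary, $C_0=(\ell+1)/c$ will do.
\end{proof}

\subsection{Errors do not accumulate}
Let $\theta(t)=t/(1+t)$, which is operator monotone on $[0,\infty)$. For small $\delta>0$, the scalar iteration $t\mapsto\theta(\delta+4t^2)$ started at~$0$ stays close to $\delta$. The next theorem shows that this stability survives when the square is replaced by a product over two cells, even though the two factors can be strongly correlated.

\begin{thm}\label{thm:correct}
Let $0<\delta\leq1$ and let $\Delta$ be a defect operator. Define $X_0=0$ and
\[
X_{n+1}=\theta\big(\delta+\Delta+4\,\kappa_0(X_n)\kappa_1(X_n)\big).
\]
Then, for any cell $\tau$, we have $\fhi(\tau(X_n))\leq5C_0\,\delta^{1/4}+o(1)$ uniformly in $n$.
\end{thm}

\begin{proof}
By induction and operator monotonicity, $0\leq X_n\leq X_{n+1}\leq1$. Given $N\geq 1$, consider the measurement with $E_n=X_n-X_{n-1}$ for $1\leq n\leq N$ and $E_\infty=1-X_N$. An outcome $Z$ read in $\tau$ satisfies $\Pro(Z\leq n)=\fhi(\tau(X_n))$. We have to bound $\Pro(Z<\infty)$.

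Place $u$ disjoint cells to the left of $\tau$ and $v$ to its right, and let $m$ be the smallest outcome read in these $u+v$ cells. Put
\[
a(u,v)=\Pro\big(Z\leq\min(m,N)\big),\qquad p(u,v)=\Pro(Z<m).
\]
Up to $o(1)$, these numbers depend only on $u,v$ and are non-increasing in both. We omit the terms $o(1)$ in the rest of the proof.

Let $(\Pi_n)_{1\leq n\leq N}$ be the measurement with outcome $\min(m,N)$. It commutes with $\tau(\cA)$. We can therefore apply $\tau$ to the inequality
\[
X_n\leq\delta+\Delta+4\,\kappa_0(X_{n-1})\kappa_1(X_{n-1}),
\]
multiply by $\Pi_n$, and sum over $n$. If $Z',Z''$ are read in $\tau\kappa_0,\tau\kappa_1$, we obtain
\[
a(u,v)\leq\delta+4\,\Pro(Z'<m,\ Z''<m).
\]
Each of the events $Z'<m$ and $Z''<m$ has probability $p(u,v)$. Their union contains the disjoint events $Z'<\min(m,Z'')$ and $Z''<\min(m,Z')$. Hence
\[
a(u,v)\leq\delta+4\big(2p(u,v)-p(u+1,v)-p(u,v+1)\big).
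\]
Sum this over $r\leq u,v<2r$. The bracket telescopes to at most $2r\,p(r,r)$. Among $r+1$ outcomes at most one is a strict minimum, so $p(r,r)\leq1/(r+1)$. It follows that
\[
a(2r,2r)\leq\delta+8/r^2.
\]

Now let $W$ be the minimum of the outcomes in $2r$ fixed increasing cells. This is a new measurement, which we read in three increasing cells. Suppose that $W_2$ is finite and at most $W_1,W_3$. Then one of the $2r$ middle outcomes is a finite minimum with at least $2r$ others on each side. This has probability at most $2r\delta+16/r$, which is at most $20\sqrt\delta$ for $r=\lceil\delta^{-1/2}\rceil$. By Proposition~\ref{prop:colour},
\[
\Pro(Z<\infty)\leq\Pro(W_2<\infty)\leq 5C_0\,\delta^{1/4}.\qedhere
\]
\end{proof}

\section{Forgetting the other places}\label{sec:arith}

\subsection{Frames and fields}
Let $\GG=\GG_0\times\GG_1$, where $\GG_0=\SL_2(\RR)$ corresponds to the given place and $\GG_1$ is the product of the groups $\SL_2(k_v)$ over the other places $v\in\Sigma$. We use the following standard facts about the congruence group $\Lambda$.
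\begin{itemize}
\item It is a lattice in $\GG$ with dense projection to each factor \cite{Mar}. In particular, each factor acts ergodically on $\cX=\Lambda\backslash\GG$.
\item The representation $\rho$ of $\GG_0$ on $L^2_0(\cX)$, the functions of mean zero, has no almost invariant vectors \cite{GJ,Clo}.
\end{itemize}
Since $\GG_0$ is connected, the second fact implies $\|\rho(\nu)\|<1$ for every probability measure $\nu$ on $\GG_0$ with continuous density. Take $\nu$ compactly supported in the open semigroup $\{g:gU\se(0,1)\}$. Passing to convolution powers, \emph{we can make $\|\rho(\nu)\|$ as small as we wish while keeping the support in this semigroup}.

We call $y\in\GG$ a \textbf{frame} and write $yU$ for the image of $U$ under its real component. Every arc can be moved into $[1/3,1/2]$ by $\SL_2(\ZZ)$. There is thus a Borel fundamental domain $\cF$ for $\Lambda$ such that $yU\se[1/3,1/2]$ for all $y\in\cF$. We normalise it to have measure~$1$ and denote by $[y]\in\cF$ the representative of $\Lambda y$.

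A \textbf{field} is a Borel map $y\mapsto a_y$ from $\GG$ to $C^*(\widehat G)$ such that
\[
0\leq a_y\leq1,\qquad a_y\in\cA_{yU},\qquad a_{\lambda y}=\lambda a_y\lambda\inv\quad(\lambda\in\Lambda).
\]
For $h\in\GG_1$, the formula $a^h_y=a_{yh}$ defines another field, because $yhU=yU$. We put
\[
I(a)=\int_\cF a_y\,dy\ \in\cA_{[1/3,1/2]}.
\]
Our first goal is to prove that $\fhi(I(a^h)-I(a))=o(1)$, uniformly in $a$ and in $h\in\GG_1$.

If $y=\mu[y]$ with $\mu\in\Lambda$, let $\fhi_y$ be the state $x\mapsto\fhi(\mu\inv x\mu)$ on $\cA_{yU}$. Thus $\fhi_{\lambda y}(\lambda x\lambda\inv)=\fhi_y(x)$ for $\lambda\in\Lambda$.

\begin{lem}\label{lem:frames}
Fix a compact subset $\cF'\se\cF$. Let $(y,y')$ range over a compact set of pairs of frames such that $yU<y'U$ are disjoint intervals in $(0,1)$. Whenever $[y],[y']\in\cF'$, we have
\[
\fhi(a_ya_{y'})=\fhi\big(\kappa_0(a_{[y]})\,\kappa_1(a_{[y']})\big)+o(1),
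\]
uniformly in $y,y'$ and the field $a$. Likewise, let $y$ range over a compact set of frames with $yU\se(0,1)$. Whenever $[y]\in\cF'$, we have $\fhi_y=\fhi+o(1)$ uniformly on the unit ball of $\cA_{yU}$.
\end{lem}

\begin{proof}
Write $y=\mu[y]$ and $y'=\mu'[y']$. Since $\Lambda$ is discrete, the quadruples $(y,y',\mu,\mu')$ in question form a compact set. For each of them, Lemma~\ref{lem:paste} provides an element of $L$ agreeing with $\kappa_0\mu\inv$ near $yU$ and with $\kappa_1\mu'^{-1}$ near $y'U$. This element also works for nearby quadruples, so finitely many elements suffice. The second statement is proved in the same way.
\end{proof}

\subsection{The amplification argument}
Fix $0<\eta\leq1/30$ and a compact symmetric generating set $K\ni1$ of $\GG_1$. Choose an integer $D$ and a measure $\nu$ as above such that
\[
2/D+2\|\rho(\nu)\|\leq\eta^4.
\]
Choose also increasing cells $\tau_1,\dots,\tau_D$, and elements $b_1,\dots,b_D\in\GG_0$ for which $b_1U<\dots<b_DU$ are disjoint subintervals of $U$. For a field $a$, define
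\[
\bar a_y=\frac1D\sum_{i=1}^D\int a_{yb_ig}\,d\nu(g),\qquad M(a)=\frac1D\sum_{i=1}^D\tau_i(I(a)).
\]
Then $\bar a$ is again a field, and $a\mapsto\bar a$ commutes with $a\mapsto a^h$. The operator $\bar a_y$ samples the field inside a single frame, whereas $M(a)$ averages over all frames. The spectral gap shows that the two give the same reading.

\begin{lem}\label{lem:mean}
For disjoint cells $\kappa,\kappa'$, we have
\[
\int_\cF\big\|\kappa(\bar a_{ys})-\kappa'(M(a))\big\|_\fhi^2\,dy\leq\eta^4+o(1),
\]
uniformly over all fields $a$ and all $s\in K$.
\end{lem}

\begin{proof}
Put $\gamma=\fhi\big(\kappa_0(I(a))\kappa_1(I(a))\big)\geq0$ and expand the square. The diagonal terms of the two sums contribute at most $2/D$ in total. Every other term is an integral of products of two values of $a$ on disjoint intervals, and we apply Lemma~\ref{lem:frames} to it. All representatives that occur are uniformly distributed in $\cF$. The restriction to $\cF'$ therefore causes an error that can be made arbitrarily small, independently of $a$ and $s$.

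The terms involving $M(a)$ have at least one factor integrated separately over $\cF$, so they equal $\gamma+o(1)$. The remaining terms are, for $i<j$,
\[
\int_\cF\fhi\big(\kappa_0(\tilde a(yb_i))\,\kappa_1(\tilde a(yb_j))\big)\,dy+o(1),
\qquad\text{where }\tilde a(z)=\int a_{[zgs]}\,d\nu(g).
\]
In the GNS space of $\fhi$, with cyclic vector $\xi$, the function $z\mapsto\kappa_0(a_{[zs]})\xi$ on $\cX$ has norm at most~$1$ and mean $\kappa_0(I(a))\xi$. Hence
\[
\int_\cF\big\|\kappa_0\big(\tilde a(z)-I(a)\big)\big\|_\fhi^2\,dz\leq\|\rho(\nu)\|^2,
\]
and similarly for $\kappa_1$. By Cauchy--Schwarz, each remaining term is at most $\gamma+2\|\rho(\nu)\|+o(1)$. The multiples of $\gamma$ add up to $-2\gamma/D\leq0$, and the lemma follows.
\end{proof}

Let $\chi(t)=\min(1,|t|/\eta)$. We test the difference between $a$ and $a^h$ with the operator
\[
P(a,h)=\chi\big(M(a^h)-M(a)\big)^2,\qquad 0\leq P(a,h)\leq1.
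\]
Since $t\leq\eta+\chi(t)^2$ on $[-1,1]$, the estimate \eqref{eq:move} gives
\begin{equation}\label{eq:test}
\fhi\big(I(a^h)-I(a)\big)\leq\eta+\fhi(P(a,h))+o(1).
\end{equation}
By Lemma~\ref{lem:op}, there is a defect operator $\Delta_0$ such that, with $Y=2\eta+\Delta_0$,
\begin{equation}\label{eq:testop}
I(a^h)-I(a)\leq Y+P(a,h)\qquad\text{for all $a$ and $h$.}
\end{equation}

\begin{prop}\label{prop:step}
There is a defect operator $\Delta$ with the following property. Let $h\in\GG_1$, and let $X\in\cA$ with $0\leq X\leq2$ satisfy $P(b,h)\leq X$ for all fields $b$. Then
\[
P(a,s\inv h)\leq30\eta+\Delta+\kappa_0(X)\kappa_1(X)
\]
for all fields $a$ and all $s\in K$.
\end{prop}

\begin{proof}[Informal explanation]
Suppose that $s\inv h$ changes the mean reading of $a$ by more than $\eta$. The bounded factor $s$ is invisible, so $h$ changes it too. Compare the sample $\bar a_y$ in one cell with a reference reading in another. They agree before we apply $h$ and disagree afterwards, so $h$ is now detected almost with certainty. This can be done in two cells at once, and each detection triggers a copy of $X$.
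\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}
Write $h'=s\inv h$. All terms $o(1)$ below are uniform in $a$, $h$, $s$ and $X$. Put $m=\kappa_2(M(a))$ and, for $i=0,1$,
\[
u_i(y)=\kappa_i(\bar a_{yh})-m,\quad
T_i=\int_\cF\chi(u_i(y))\,dy,\quad
R_i=\int_\cF\chi\big(\kappa_i(\bar a_y)-m\big)\,dy.
\]
By Lemma~\ref{lem:mean}, $\fhi(R_i)\leq\eta+o(1)$.

We first bound $T_0T_1$ from above. For every real number $t$, the formula $b_y=\chi(\bar a_y-t)$ defines a field. Thus \eqref{eq:testop} and the hypothesis give
\[
\int_\cF\chi(\bar a_{yh}-t)\,dy\leq\int_\cF\chi(\bar a_y-t)\,dy+Y+X.
\]
Apply $\kappa_i$. As $m$ commutes with $\kappa_i(\cA)$, we may substitute $m$ for $t$: the inequality holds in $C(\operatorname{sp}m,\cA)$, which maps to $\cA$ by $x\otimes f\mapsto\kappa_i(x)f(m)$. We obtain
\[
0\leq T_i\leq R_i+\kappa_i(Y)+\kappa_i(X).
\]
All operators with index~$0$ here commute with all those with index~$1$. Using $T_1\leq1$ and $X\leq2$, we deduce
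\begin{align*}
T_0T_1&\leq R_0+\kappa_0(Y)+\kappa_0(X)T_1\\
&\leq R_0+\kappa_0(Y)+2\big(R_1+\kappa_1(Y)\big)+\kappa_0(X)\kappa_1(X).
\end{align*}
Consequently,
\begin{equation}\label{eq:upper}
\fhi(T_0T_1)\leq9\eta+\fhi\big(\kappa_0(X)\kappa_1(X)\big)+o(1).
\end{equation}

For a lower bound, let $e=\kappa_3\big(M(a^{h'})-M(a)\big)$. Then $u_i(y)-e$ is the sum of the three terms
\[
\kappa_i(\bar a_{yh})-\kappa_3(M(a^{h'})),\qquad
\kappa_3(M(a))-\kappa_i(\bar a_y),\qquad
\kappa_i(\bar a_y)-\kappa_2(M(a)).
\]
Lemma~\ref{lem:mean} applies to each of them. For the first, use the field $a^{h'}$ and note that $yh=ysh'$. Therefore
\[
\int_\cF\fhi\big(|u_i(y)-e|\big)\,dy\leq3\eta^2+o(1).
\]
The operators $e$, $u_0(y)$ and $u_1(y')$ commute. Since $\chi$ is $\eta\inv$-Lipschitz with values in $[0,1]$, we have
\[
\chi(e)^2\leq\chi(u_0(y))\,\chi(u_1(y'))+\eta\inv\big(|u_0(y)-e|+|u_1(y')-e|\big).
\]
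Integrating over $y$ and $y'$ gives $\fhi(\chi(e)^2)\leq\fhi(T_0T_1)+6\eta+o(1)$. Now $\chi(e)^2=\kappa_3(P(a,h'))$. Together with \eqref{eq:move} and \eqref{eq:upper}, this shows that
\[
\fhi\big(P(a,h')-\kappa_0(X)\kappa_1(X)\big)\leq15\eta+o(1).
\]
Lemma~\ref{lem:op} concludes the proof.
\end{proof}

\begin{cor}\label{cor:avg}
We have $\fhi(I(a^h)-I(a))=o(1)$, uniformly over all fields $a$ and all $h\in\GG_1$.
\end{cor}

\begin{proof}
Define $X_n$ as in Theorem~\ref{thm:correct}, with $\delta=30\eta$ and with $\Delta$ from Proposition~\ref{prop:step}. We claim that $P(a,h)\leq2X_n$ for all $a$ and all $h\in K^n$. This is clear for $n=0$. Assume it for $n$, and let $P=P(a,h')$ with $h'\in K^{n+1}$. Since $0\leq P\leq1$ and $\theta$ is operator monotone, the proposition gives
\[
P\leq2\theta(P)\leq2\theta\big(30\eta+\Delta+4\,\kappa_0(X_n)\kappa_1(X_n)\big)=2X_{n+1}.
\]
This proves the claim. By \eqref{eq:test}, \eqref{eq:move} and Theorem~\ref{thm:correct}, it follows that
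\[
\fhi\big(I(a^h)-I(a)\big)\leq\eta+10C_0(30\eta)^{1/4}+o(1)
\]
for all $a$ and $h$. Here $\eta$ is arbitrarily small, and replacing $a$ by $1-a$ gives the opposite inequality.
\end{proof}

\subsection{From averages to individual matrices}
For a frame $y$ and $h\in\GG_1$, the number
\[
d(y,h)=\sup\big\{\fhi_y(x)-\fhi_{yh}(x):x\in\cA_{yU},\ 0\leq x\leq1\big\}
\]
depends only on $\Lambda y$ and $h$. It is half the norm distance between two states. Hence it is $[0,1]$-valued and satisfies
\begin{equation}\label{eq:metric}
d(y,h)=d(yh,h\inv),\qquad d(y,hh')\leq d(y,h)+d(yh,h').
\end{equation}
It suffices to take the supremum over the truncations to $[0,1]$ of those self-adjoint elements of the group algebra over $\QQ(i)$ that are supported in $yU$. There are countably many of these. So $d$ is Borel, and for given $h$ some field $a$ attains the supremum everywhere up to any prescribed error. For any field we have
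\[
\int_\cF\big(\fhi_y(a_y)-\fhi_{yh}(a_y)\big)\,dy=\fhi\big(I(a)-I(a^{h\inv})\big).
\]
Corollary~\ref{cor:avg} thus implies
\begin{equation}\label{eq:davg}
\sup_{h\in\GG_1}\int_\cX d(y,h)\,dy=o(1).
\end{equation}
A given matrix $\lambda$ occurs only on a tiny part of $\cX$. To control it, we use that a long random path contains every possible step.

\begin{lem}\label{lem:walk}
If $\int_\cX d(y,h)\,dy\leq\eps$ for all $h\in\GG_1$, then there is $f\geq0$ on $\cX$ with $\int f\leq\eps$ such that
\[
d(y,h)\leq f(y)+f(yh)+\eps\qquad\text{for almost all $(y,h)\in\cX\times\GG_1$.}
\]
\end{lem}

\begin{proof}
Let $\mu$ be a symmetric probability measure on $\GG_1$ equivalent to the Haar measure. Put
\[
f_N(y)=\frac1N\sum_{n=0}^{N-1}\int d(y,h)\,d\mu^{*n}(h),
\]
and let $f$ be a weak limit of a subsequence in $L^2(\cX)$. Then $f\geq0$ and $\int f\leq\eps$.

Take $y_0$ uniform in $\cX$ and independent steps $s_1,s_2,\dots$ of law $\mu$. Write $y_n=y_0s_1\cdots s_n$ and $d_{m,n}=d(y_m,s_{m+1}\cdots s_n)$. For a measurable set $W\se\cX\times\GG_1$, let $1_n=1_W(y_n,s_{n+1})$. By \eqref{eq:metric},
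\[
d_{n,n+1}\leq d_{0,n}+d_{n+1,N}+d_{0,N}\qquad(0\leq n<N).
\]
Multiply by $1_n$, take expectations and average over $n$. Given $(y_n,s_{n+1})$, both the reversed past and the future have independent steps of law $\mu$. Integrating for the measure $dy\,d\mu(h)$, we obtain
\[
\int_Wd(y,h)\leq\int_W\big(f_N(y)+f_N(yh)\big)+\EE\Big(d_{0,N}\,\frac1N\sum_{n<N}1_n\Big).
\]
As $\GG_1$ is ergodic on $\cX$, the random ergodic theorem \cite{Kak} shows that the last average converges in $L^1$ to the measure $|W|$ of $W$. Since $\EE d_{0,N}\leq\eps$, the last term is at most $\eps|W|$ in the limit. This holds for every $W$, whence the statement.
\end{proof}

\begin{thm}\label{thm:local}
Let $J\se(0,1)$ be a compact interval and $\Omega\se\GG_0$ a compact set with $\Omega J\se(0,1)$. Then
\[
\fhi(\lambda x\lambda\inv)=\fhi(x)+o(1),
\]
uniformly over all $\lambda\in\Lambda$ with real component in $\Omega$ and all $x\in\cA_J$ with $\|x\|\leq1$.
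\end{thm}

\begin{proof}
We can assume $0\leq x\leq1$. Choose a compact set $V\se\GG_0$ of positive measure such that $J\se vU$ and $vU\cup\Omega vU\se(0,1)$ for all $v\in V$. Choose also a compact set $W\se\GG_1$ of positive measure. Given $\lambda=(\lambda_0,\lambda_1)$, take $v\in V$ and $w,w'\in W$ independently and uniformly at random, and put
\[
y=(v,w),\qquad y'=(\lambda_0v,w'),\qquad h=w\inv\lambda_1\inv w'.
\]
Then $y'=\lambda yh$, so that
\[
\big|\fhi_y(x)-\fhi_{y'}(\lambda x\lambda\inv)\big|\leq d(y,h).
\]
The frames $y,y'$ stay in a fixed compact set, which meets each $\Lambda$-orbit in a bounded number of points. Hence the laws of $[y]$ and $[y']$ have densities bounded by a constant $C$ independent of $\lambda$. Moreover, the law of $(\Lambda y,h)$ is absolutely continuous on $\cX\times\GG_1$. Now \eqref{eq:davg} and Lemma~\ref{lem:walk} give $\EE\,d(y,h)=o(1)$.

Finally, we apply the second part of Lemma~\ref{lem:frames} with $\cF'$ of measure close to~$1$. By the same density bound, both $\EE|\fhi_y(x)-\fhi(x)|$ and $\EE|\fhi_{y'}(\lambda x\lambda\inv)-\fhi(\lambda x\lambda\inv)|$ are $o(1)$.
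\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Some $\gamma\in\SL_2(\ZZ)$ maps an interval containing $J\cup\Omega J$ into $(0,1)$, and it agrees on that interval with an element of $H_\QQ(\ZZ)<G$. Conjugating by this element replaces $J$ by $\gamma J$ and $\Omega$ by $\gamma\Omega\gamma\inv$. We can then apply Theorem~\ref{thm:local} to the states on $\cA=C^*(L)$ defined by $\fhi_n|_L$.
\end{proof}

\section{The Haagerup property}

\subsection{Non-integral coefficients}
\begin{cor}\label{cor:L}
For $A$ and $G$ as in Theorem~\ref{thm:main}, the group $L$ of elements supported in $[0,1]$ does not have the Haagerup property.
\end{cor}

\begin{proof}
Take $g\neq1$ in $L$ supported in a compact interval $J\se(0,1)$, and a compact neighbourhood $\Omega$ of the identity in $\SL_2(\RR)$ with $\Omega J\se(0,1)$. Since $\Lambda$ is dense in $\SL_2(\RR)$, the conjugates $\lambda g\lambda\inv$ with $\lambda\in\Lambda\cap\Omega$ have infinitely many distinct supports. By Theorem~\ref{thm:local}, normalised positive definite functions tending to~$1$ pointwise on $L$ do so uniformly on this infinite set. They cannot all vanish at infinity.
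\end{proof}

If a ring $A$ contains an algebraic number $\alpha\notin\ZZ$, then $H(A)$ contains $H(\ZZ[\alpha])$. This proves the first statement of Theorem~\ref{thm:rings}.

\begin{proof}[Proof of Theorem~\ref{thm:LM}]
The Lodha--Moore group $G_{\mathrm{LM}}$ is generated by $H_\QQ(\ZZ)$ and the map $c$ which equals $2t/(1+t)$ on $U$ and is the identity elsewhere \cite{LM}. By Corollary~\ref{cor:L} for $H_\QQ(\ZZ[1/2])$, it suffices to show that $G_{\mathrm{LM}}$ contains every homeomorphism $g$ supported in $U$ that has rational breakpoints and whose pieces are integer matrices with determinant a power of~$2$.

Normalise these matrices to have coprime entries, and argue by induction on the largest determinant. If it is~$1$, then $g\in H_\QQ(\ZZ)$. Otherwise, a piece $M$ with $\det M>1$ has rank one modulo~$2$, and its kernel is a point $v\in\PP^1(\mathbf F_2)$. The two endpoints and the mediant of a Farey interval reduce to the three distinct points of $\PP^1(\mathbf F_2)$. We can therefore cut the domain of this piece into Farey intervals $\gamma U$, each with an endpoint reducing to $v$.

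Let $e,e'$ be primitive vectors representing this endpoint and the other one; they form a basis of $\ZZ^2$. One of the two maps $\gamma c^{\pm1}\gamma\inv$ is given on $\gamma U$ by the matrix $N$ with $Ne=e$ and $Ne'=2e'$. It belongs to $G_{\mathrm{LM}}$, because $\gamma|_U$ extends to an element of $H_\QQ(\ZZ)$. Now $MN/2$ is an integer matrix of determinant $(\det M)/2$. Precomposing $g$ with all these maps therefore lowers the largest determinant.
\end{proof}

\subsection{Integral coefficients}
The group $\Gamma_\varnothing$ is larger than $F$, since it allows quadratic irrational breakpoints. A small modification of Farley's argument \cite{Far} handles these and completes the proof of Theorem~\ref{thm:rings}.

\begin{prop}\label{prop:integral}
The group $\Gamma_\varnothing$ has the Haagerup property.
\end{prop}

\begin{proof}
We use the usual homeomorphism $\RR\to(0,1)$ that matches Farey intervals with standard dyadic intervals \cite[\S7]{CFP}. It conjugates $\Gamma_\varnothing$ to a group of piecewise affine maps whose pieces are of the form $x\mapsto2^nx+r$ with $r\in\ZZ[1/2]$. Every breakpoint is rational, since two distinct maps of this form agree there. The Haagerup property passes to directed unions \cite[6.1.1]{CCJJV}. We can therefore restrict to the subgroup with breakpoints in $\frac1q\ZZ[1/2]$, for a fixed odd $q$.

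Let $\cI$ be the set of intervals $[j,j+1]/(2^nq)$ in $[0,1]$, where $n\geq0$ is called the level. Say that $I\in\cI$ is \emph{good} for $g$ if $g$ maps it affinely onto a member of $\cI$. The number $b(g)$ of intervals that are not good is finite, and the halves of a good interval are good.

Consider the set of pairs $(g,I)$, where $(g,I)$ and $(g',I')$ are identified if $g'^{-1}g$ maps $I$ affinely onto $I'$. The group acts on this set by left multiplication, and $\cI$ embeds into it by $I\mapsto(1,I)$. We have $|g\cI\mathbin\triangle\cI|=b(g)+b(g\inv)$, so this function of $g$ is conditionally negative definite. If $b(g)\leq n$, then all intervals of level $n$ are good. Thus $g$ is determined by a partition of $[0,1]$ into $2^nq$ members of $\cI$, and there are finitely many such partitions. The function is therefore proper.
\end{proof}

\section{Additional comments}
The rigidity cannot be traced to the piecewise affine elements alone. Those of $H_\QQ(\ZZ[1/2])$ that are supported in $U$ have pieces $x\mapsto2^nx+r$ and rational breakpoints. By the proof of Proposition~\ref{prop:integral}, they form a group with the Haagerup property.

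Theorem~\ref{thm:rings} does not settle all subrings of $\RR$. We do not know whether $H(\ZZ[\pi])$ has the Haagerup property. In that case $\SL_2(\ZZ[\pi])$ is not a lattice of the kind used above, and we have no substitute for Lemma~\ref{lem:mean}. On the other hand, Theorem~\ref{thm:correct} involves no arithmetic. It only uses commuting copies of a group that are moved around by Thompson's group, so it remains available for this question.

Finally, all our estimates concern almost invariant vectors and hence equivariant maps to Hilbert spaces. They do not decide whether the groups $\Gamma_S$ embed coarsely into a Hilbert space when $S\neq\varnothing$.

\end{document}
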